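\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}

\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\cEnd}{\mathcal End}\newcommand{\cHom}{\mathcal Hom}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\NS}{NS}\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

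\begin{document}
\title{\bf A derived Torelli theorem for irreducible symplectic orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the parallel transport Hodge isometries between irreducible symplectic orbifolds are exactly the maps induced by filtered Fourier--Mukai equivalences. This strengthens the Hodge version of the global Torelli theorem: every such isometry is realized, whatever it does to the K\"ahler cone, and parallel transport is characterized without reference to deformations. The result allows an arbitrary twist in $H^{0,2}$, and makes no assumption on projectivity, on $b_2$ or on the deformation type. For a very general twist every equivalence is filtered, and we obtain a complete derived Torelli theorem.
\end{abstract}

\section{Introduction}

An \emph{irreducible symplectic orbifold} is a compact K\"ahler space $X$ with quotient singularities in codimension at least $4$, whose smooth locus is simply connected and carries a symplectic form $\sigma$ spanning its holomorphic $2$-forms. The smooth ones are the compact hyperk\"ahler manifolds. For these, Markman \cite{Mar} deduced from the work of Huybrechts and Verbitsky a Torelli theorem phrased in terms of Hodge structures. Menet and Riess \cite[Theorem 1.1]{MR} extended it to orbifolds. They show that $X$ and $X'$ are bimeromorphic exactly when some parallel transport operator $f\colon H^2(X,\Z)\to H^2(X',\Z)$ is a Hodge isometry, and that such an $f$ comes from an isomorphism exactly when it makes the two K\"ahler cones meet. Versions with more general singularities are given in \cite{BL} and \cite[Theorem 4.9]{LMP}.

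This theorem leaves two questions. First, it realizes only those $f$ which respect the K\"ahler cones, and one would like to realize all of them. Second, being a parallel transport operator is a condition on families, and one would like a criterion involving only $X$ and $X'$. We answer both by passing from isomorphisms to derived equivalences.

Let $X$ and $X'$ have dimension $2n$. For $\beta\in H^{0,2}(X)$, let $D(X,\beta)$ be the bounded coherent derived category of orbifold sheaves twisted by $\exp(2\pi i\beta)\in H^2(X,\cO^\times)$, and put $D(X)=D(X,0)$. We write $\beta_1\equiv\beta_2$ if the two twists agree, and call $\beta$ \emph{torsion} if its twist is. By an \emph{equivalence} we mean an invertible Fourier--Mukai kernel $K$. It is \emph{filtered} if $\ch_j(K)=0$ for $j<2n$, that is, if its action on rational cohomology does not lower degrees. It then \emph{induces} $f$ if the correspondence $\ch_{2n}(K)$ acts as the identity on $H^0$ and as $f$ on $H^2$.

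\begin{thm}\label{main}
Let $X$ and $X'$ be irreducible symplectic orbifolds of the same dimension.
\begin{itemize}
\item[(i)] They are bimeromorphic if and only if there is a filtered equivalence $D(X)\to D(X')$.
\item[(ii)] Let $\beta\in H^{0,2}(X)$ and $\beta'\in H^{0,2}(X')$. A linear map $f\colon H^2(X,\Q)\to H^2(X',\Q)$ is induced by a filtered equivalence $D(X,\beta)\to D(X',\beta')$ if and only if it is a parallel transport Hodge isometry and $f(\beta)\equiv\beta'$. Up to a shift, every filtered equivalence induces such a map.
\end{itemize}
\end{thm}

The orbifolds are not assumed to be deformation equivalent, and $f$ is not assumed to be integral or to preserve the Beauville--Bogomolov form. For most twists, the word ``filtered'' can be dropped as well.

\begin{thm}\label{twisted}
Let $X$ and $X'$ be as above. There is a countable set $\Sigma\subset H^{0,2}(X)$ such that, for $\beta\notin\Sigma$ and any $\beta'$, every equivalence $D(X,\beta)\to D(X',\beta')$ is filtered, and the following are equivalent:
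\begin{itemize}
\item[(a)] there is an equivalence $D(X,\beta)\to D(X',\beta')$;
\item[(b)] there is a parallel transport Hodge isometry $f$ with $f(\beta)\equiv\beta'$;
\item[(c)] there is a bimeromorphic map $g\colon X\dashrightarrow X'$ with $g_*\beta\equiv\beta'$.
\end{itemize}
If $X$ and $X'$ are projective, one can take for $\Sigma$ the set of torsion classes.
\end{thm}

An exceptional set is needed, since projective K3 surfaces can have non-isomorphic Fourier--Mukai partners. We do not classify the non-filtered equivalences that occur for $\beta\in\Sigma$.

For untwisted projective K3 surfaces, Theorem \ref{main} follows from the strong form of the Mukai--Orlov theorem (\cite[Chapter 10]{Huy}, \cite{HMS}). Filtered equivalences were introduced by Lieblich and Olsson, who ask in \cite{LO} when conditions of this kind force birationality. For projective hyperk\"ahler manifolds, the cohomological action of equivalences was studied by Taelman \cite{Tae} and Beckmann \cite{Bec}. Beckmann obtains a Hodge isometry of $H^2$ from an equivalence preserving the class of a point, but not a parallel transport operator in general. In the opposite direction, Theorem \ref{main} contains the D-equivalence conjecture of Bondal--Orlov and Kawamata for irreducible symplectic orbifolds. This conjecture has been proved for projective manifolds of the known deformation types; see \cite{MSYZ,HS,DWZ} and the references there. Kaledin \cite{Ka2} treated symplectic resolutions \'etale locally over the base.

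To extract a parallel transport operator from a kernel, we deform the kernel to a non-projective orbifold, as is done formally for K3 surfaces in \cite{HMS}. We also deform the twist, which forces the support to become isotropic. To construct kernels, we cross the walls of the K\"ahler cone one at a time. Here we follow Kaledin's method \cite{Ka2}, which is to quantize a twistor deformation in characteristic $p$. We add two ingredients: the resulting algebras are locally independent of all choices, so that they can be glued, and a count of Poisson traces in the manner of Etingof and Schedler \cite{ES} shows that most of them generate.

Section \ref{reminders} collects the results that we quote. In Section \ref{converse} we pass from equivalences to parallel transport. Section \ref{walls} treats wall crossing and completes the proofs of both theorems, assuming the existence of certain tilting bundles. These are constructed in Section \ref{tilting}.

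\section{Reminder on orbifolds and their derived categories}\label{reminders}

\subsection{Symplectic orbifolds}

We regard an orbifold as a smooth Deligne--Mumford stack when speaking of sheaves and forms. The lattice $H^2(X,\Z)$ is that of the underlying space, and $q$ is its Beauville--Bogomolov form, through which curve classes are viewed in $\NS(X)_\Q$. We use the following facts on irreducible symplectic orbifolds.
\begin{itemize}
\item[(M1)] The Kuranishi family is a locally trivial family of such orbifolds over a smooth base, and its period map is a local isomorphism. The form $q$ has signature $(3,b_2-3)$ and satisfies the Fujiki relation. If $\NS(X)$ contains a class of positive square, then $X$ is projective \cite{Men}.
\item[(M2)] The Torelli theorem \cite[Theorem 1.1]{MR} recalled in the introduction.
\item[(M3)] A bimeromorphic map is an isomorphism in codimension $1$ and induces a parallel transport Hodge isometry. It is an isomorphism if neither side contains a curve \cite[Lemma 3.2, Propositions 3.3 and 3.5]{MR}.
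\item[(M4)] In a deformation class with $b_2\geq5$, the primitive integral classes of negative square which span extremal rays of Mori cones have bounded square \cite[Propositions 4.10 and 4.13]{MR}.
\item[(M5)] A nef class $\alpha$ with $q(\alpha)>0$ is the pullback of a K\"ahler class under a bimeromorphic morphism, with Moishezon fibers, onto a normal compact K\"ahler space. This is a case of the base-point-free theorem of Hacon and Xie \cite[Theorem 1.4]{HX}.
\end{itemize}
Fact (M5) enters only in Section \ref{proof}. For projective $X$ the classes used there can be taken in $\NS(X)_\R$, and the classical base-point-free theorem suffices.

\subsection{Twisted complexes}\label{superconn}

Let $Z$ be a compact complex orbifold, and represent $\beta\in H^2(Z,\cO)$ by a $\bar\partial$-closed $(0,2)$-form. An object of $D(Z,\beta)$ is given by a bounded graded $C^\infty$ vector bundle $E$ with an antiholomorphic superconnection $\mathbb E$ of total degree $1$ such that $\mathbb E^2=2\pi i\beta$. Its self-extensions are computed by the elliptic complex $(A^{0,\bullet}(\End E),[\mathbb E,\cdot\,])$. See \cite{Blo}, and \cite{MTTW} for orbifolds. The construction of $\mathbb E$ is unchanged by the twist, because $\beta$ is central and $\bar\partial$-closed.

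We define the Chern character to be $\ch(E)\in H^*(Z,\Q)$. It is constant in families. Changing the $C^\infty$ trivialization of the gerbe multiplies it by the character of a line bundle, which affects neither the condition of being filtered nor the induced map. For an irreducible symplectic orbifold, $\beta\equiv0$ means that $\beta$ is the $(0,2)$-part of a class in $H^2(X_{reg},\Z)$, the second integral cohomology of the stack.

\subsection{Generators}

Let $\pi\colon\cX\to V$ be a proper morphism from a tame Deligne--Mumford stack to a Noetherian affine scheme. Assume that the coarse space has an ample line bundle, and that some vector bundle $\mathcal V$ contains all irreducible representations of all stabilizers. For us, $\mathcal V$ is a sum of tensor powers of the tangent bundle.

An Azumaya algebra $\cA$ on $\cX$ is \emph{acyclic} if $R^i\pi_*\cA=0$ for $i>0$. It \emph{generates} at $y\in V$ if, over $\cO_{V,y}$, all perfect complexes of right $\cA$-modules lie in the thick subcategory $\langle\cA\rangle$. A vector bundle $E$ is \emph{tilting} if $\cEnd(E)$ is acyclic and generates at every point. We use the same words for analytic germs along the fibers. For $E$ tilting, $R\pi_*\cHom(E,-)$ identifies perfect complexes on $\cX$ with perfect complexes over $\pi_*\cEnd(E)$.

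\begin{lemma}\label{gen}
\begin{itemize}
\item[(i)] Generation is an open condition, preserved by base change and analytification.
\item[(ii)] Over a local ring $O$, an acyclic $\cA$ generates if and only if $R\Gamma(N)\neq0$ for every nonzero $N\in D^-_{coh}(\cA)$. Hence generation descends along flat local homomorphisms, and lifts from $O/a$ to $O$ if $a$ lies in the maximal ideal and is a nonzerodivisor on $\cX$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose an ample line bundle generated by $c$ sections, and let $G$ be the sum of $c$ consecutive twists of $\mathcal V$. Koszul complexes put all twists of $\mathcal V$ in $\langle G\rangle$. A perfect complex can be resolved to any length by sums of twists of $\cA\otimes\mathcal V$, and it is a summand of a long enough partial resolution. So generation is the single condition $\cA\otimes G\in\langle\cA\rangle$, algebraically or analytically. This gives (i), and the ``only if'' part of (ii).

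Conversely, $R\Gamma$ kills the cone of $R\Gamma(N)\otimes^L_{\Gamma(\cA)}\cA\to N$. If this cone vanishes, $N$ is a bounded above complex of finite free modules. If $N$ is perfect, it is a summand of a truncation of that complex. The last assertions follow from faithful flatness and Nakayama's lemma.
\end{proof}

\section{From equivalences to parallel transport}\label{converse}

Put $Z=X\times X'$. A kernel $K\in D(Z,\beta'-\beta)$ has derived restrictions $K_x$ to the slices $\{x\}\times X'$. We call $K$ \emph{pointlike} if $\End(K_x)=\C$ and $\Ext^{<0}(K_x,K_x)=0$ for all $x$ in some nonempty open subset of $X_{reg}$, and if the same holds with the factors exchanged. Equivalences are pointlike.

\subsection{The support of a twisted kernel}

\begin{lemma}\label{support}
There is a countable set $\Sigma\subset H^{0,2}(X)$, depending only on $X$ and $X'$, with the following property. Let $\beta\notin\Sigma$ and let $K\in D(Z,\beta'-\beta)$ be pointlike. Then $\ch_j(K)=0$ for $j<2n$, and
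\[\ch_{2n}(K)=\pm[\Gamma_g]+\sum m_i[W_i].\]
Here $\Gamma_g$ is the graph of a bimeromorphic map with $g_*\beta\equiv\beta'$, and the subvarieties $W_i$ dominate neither factor. If $X$ and $X'$ are projective, one can take for $\Sigma$ the set of torsion classes.
\end{lemma}

\begin{proof}
Let $W$ be a component of the support, of dimension $d$, and let $\widetilde W$ be a K\"ahler resolution of this substack. Some cohomology sheaf of $K$ has positive rank on $\widetilde W$, and its determinant trivializes a power of the twist. Thus
\begin{equation}\label{rational}
(\beta'-\beta)|_{\widetilde W}=c^{0,2}\quad\text{for some }c\in H^2(\widetilde W,\Q).
\end{equation}
Let $\rho_1,\rho_2$ be the pullbacks of $\sigma,\sigma'$ to $\widetilde W$. We first arrange that
\begin{equation}\label{proportional}
\rho_2=a\rho_1\quad\text{for some }a\in\C^*.
\end{equation}
This is trivial if $d\leq1$. Otherwise fix a K\"ahler class $\omega$ on $Z$ and put $\langle u,v\rangle=\int_{\widetilde W}uv\,\omega^{d-2}$. Then $\langle\rho,\bar\rho\rangle>0$ for every nonzero holomorphic $2$-form $\rho$. The numbers $\langle\rho_i,\bar\rho_j\rangle$ and $\langle\rho_i,c\rangle$ are values of finitely many fixed classes on rational homology classes of $Z$. So they lie in a countable field $\mathbb K$ independent of $K$ and $W$. Put $\Sigma=\mathbb K\bar\sigma$, and write $\beta=s\bar\sigma$, $\beta'=s'\bar\sigma'$. By \eqref{rational},
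\[s'\langle\rho_i,\bar\rho_2\rangle-s\langle\rho_i,\bar\rho_1\rangle\in\mathbb K\qquad(i=1,2).\]
As $s\notin\mathbb K$, the forms $\rho_1,\rho_2$ are linearly dependent. Moreover, if $\rho_1\neq0$ then $\rho_2\neq0$ and $s'\notin\mathbb K$. Some component dominates $X$, so $s'\notin\mathbb K$. By symmetry $\rho_2\neq0$ implies $\rho_1\neq0$, and \eqref{proportional} follows.

Suppose instead that $X$ and $X'$ are projective and $\beta$ is not torsion. Let $T,T'$ be the transcendental parts of their rational second cohomology; they are irreducible Hodge structures. By semisimplicity we may take $c$ in the image of $T\oplus T'$. Then \eqref{rational} gives $\rho_1\in\C\rho_2$. If $\rho_1\neq0$, then $T$ and $T'$ embed in $H^2(\widetilde W,\Q)$ with the same image, so $\beta'$ is not torsion either. We obtain \eqref{proportional} as before.

By \eqref{proportional}, $W$ is isotropic for the symplectic form $\sigma'-a\sigma$, so $d\leq2n$. Also $W$ dominates $X$ if and only if $\rho_1^n\neq0$, if and only if it dominates $X'$. Hence $K_x$ has finite support in $X'_{reg}$ for general $x$. Where the pointlike condition holds, $K_x$ is then a shifted skyscraper sheaf \cite[Lemma 4.5]{Huy}. The same is true on the other side. So exactly one component is dominant, it is the graph of a bimeromorphic map $g$, and $K$ is generically a shifted line bundle on it. The statements on $\ch(K)$ follow, since this class is supported on the support of $K$.

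For $W=\Gamma_g$ the rank is one, so $c$ can be taken integral. The map $\widetilde W\to X'$ is an isomorphism outside codimension $2$ in $X'$. Therefore the pushforward of $c$ lies in $H^2(X'_{reg},\Z)$, and its $(0,2)$-part is $\beta'-g_*\beta$.
\end{proof}

\subsection{Deformations of a filtered equivalence}

Let $K\colon D(X,\beta)\to D(X',\beta')$ be a filtered equivalence, and put $\gamma=\ch_{2n}(K)$. Trivialize the Kuranishi family of $X$ differentiably, in such a way that the complex structure depends holomorphically on the parameter. A point $(b,s)\in\Def(X)\times\C$ gives the orbifold $X_b$, twisted by the $(0,2)$-part of the closed form $s\bar\sigma$. Let $P$ be the germ of $\Def(X)\times\C$ at the point giving $(X,\beta)$, and define $P'$ likewise.

\begin{prop}\label{deform}
The kernel $K$ deforms, with constant underlying $C^\infty$ bundle, along the graph $N$ of an isomorphism $P\to P'$. This isomorphism lies over an isomorphism $\Def(X)\to\Def(X')$, and $\gamma$ is a Hodge class at every point of $N$.
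\end{prop}

\begin{proof}
Represent $K$ by $(E,\mathbb E)$, and add a $(1,0)$-connection to $\mathbb E$ to get a superconnection $\mathbb A$. For $z=(b,s,b',s')\in P\times P'$, let $F_z^\bullet$ be the Hodge filtration on the forms $A^\bullet$ of $Z$, and put $\Theta_z=2\pi i(s'\bar\sigma'-s\bar\sigma)$. We denote the base point by $0$. For $u\in A^{0,\bullet}(\End E)$ of total degree $1$, set
\[R=(\mathbb A+u)^2-\Theta_z,\]
and let $\bar R$ be the projection of $R$ to $A^{0,\bullet}(\End E)$ along $F^1_z$. A solution of $\bar R=0$ is a twisted complex on $X_b\times X'_{b'}$. At $z=0$, $u=0$, the form $R_0$ lies in $F_0^1$ and represents the Atiyah class $\mathrm{at}$. We use the semiregularity map \cite{BF}
\[\theta\colon\Ext^2(K,K)\to H^{2n}(Z,\Omega^{2n-2}),\qquad o\mapsto\tr(o\circ\mathrm{at}^{2n-2}),\]
where traces are supertraces.

\smallskip\noindent\textbf{Step 1: The obstruction map.}
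We follow Kuranishi's method. Let $d_0=[\mathbb E,\cdot\,]$, with Green operator $G$. The implicit function theorem and elliptic regularity give a holomorphic map $z\mapsto u(z)\in\operatorname{im}d_0^*$ with $u(0)=0$ and $d_0^*\bar R=0$. Let $\ob(z)\in\Ext^2(K,K)$ be the harmonic part of $\bar R$. The Bianchi identity reads $d_z\bar R=0$, where $d_z-d_0$ is a first order operator vanishing at $0$. Hence
\[\bar R=\ob+Gd_0^*(d_0-d_z)\bar R.\]
Let $I\subset\mathfrak m\subset\cO_{P\times P'}$ be the ideal generated by the components of $\ob$, and $N$ its zero space. The displayed equation shows that $\bar R=0$ on $N$, and that $\bar R=\ob$ modulo $\mathfrak mI$.

\smallskip\noindent\textbf{Step 2: $\theta\circ\ob$ vanishes modulo $\mathfrak mI$.}
Put $j=2n-1$ and work over $\Lambda=\cO/(\mathfrak mI+\mathfrak m^k)$. Let $J\subset\Lambda$ be the image of $I$. By Chern--Weil theory, $\tr(R^j)$ is closed and its class is a combination of the $\ch_i(K)\Theta_z^{j-i}$ with $i\leq j$. It is therefore exact. Since $\mathfrak mJ=0$, its image in the $\Lambda$-flat complex $C_\Lambda=(A^\bullet\otimes\Lambda)/F_z^j$ is $j\tr(\ob\cdot R_0^{j-1})$.

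By Hodge theory $H^*(Z,\C)\to H^*(C_\C)$ is onto, and this map factors through $H^*(C_\Lambda)$. So the cohomology of $C_\Lambda$ is free and commutes with base change, and $H^*(C_\C)\otimes J$ injects into it. Also $H^{j+1}(Z,\Omega^{j-1})$ injects into $H^{2j}(C_\C)$. Thus $\theta\circ\ob=0$ over $\Lambda$. Letting $k$ grow proves the claim. In particular the differential $d\ob$ at $0$ takes values in $\ker\theta$.

\smallskip\noindent\textbf{Step 3: $\dim\ker\theta\leq\dim P$.}
As $K$ is invertible, $\Ext^2(K,K)=\Ext^2_{X\times X}(\cO_\Delta,\cO_\Delta)$. The fixed loci of nontrivial stabilizer elements have codimension at least $4$ and do not contribute in this degree. By the local-to-global spectral sequence, the kernel of the edge map to $H^0(X,\wedge^2T_X)$ has dimension at most $h^1(T_X)+h^2(\cO_X)=\dim P$. The value of the edge map at $x\in X_{reg}$ is the restriction $o_x\in\Ext^2(K_x,K_x)$.

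The algebra $\Ext^*(K_x,K_x)$ is the exterior algebra on the image of the Kodaira--Spencer isomorphism $\kappa\colon T_xX\to\Ext^1(K_x,K_x)$. By Serre duality, the trace is an isomorphism from its top degree part to $H^{2n}(X',\cO)$. Consider the K\"unneth component of $\theta(o)$ in $H^0(X,\Omega^{2n-2})\otimes H^{2n}(X',\cO)$. Its value on $v_1,\dots,v_{2n-2}\in T_xX$ is a nonzero constant times
\[\tr\big(o_x\,\kappa(v_1)\cdots\kappa(v_{2n-2})\big).\]
So $\theta(o)=0$ forces $o_x=0$ for all $x$, which proves the bound. The same computation for $\tr(\mathrm{at}^{2n})$ shows that $\gamma_*(\bar\sigma^n)\neq0$.

\smallskip\noindent\textbf{Step 4: $d\ob$ is injective on the tangent space of $P$.}
A vector in the kernel gives a first order deformation of $(X,\beta)$ along which $K$ deforms, with $(X',\beta')$ fixed. Convolving with the inverse kernel, we deform $\cO_\Delta$ while keeping its second factor fixed. Over $X_{reg}$, such a deformation is a twisted line bundle on the graph of a trivialization. So the deformations of $X$ and of the twist are both trivial over $X_{reg}$. The groups $H^1(T_X)$ and $H^2(\cO_X)$ inject into their counterparts on $X_{reg}$, because the complement has codimension at least $4$. Hence the vector is zero.

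\smallskip\noindent\textbf{Step 5: Conclusion.}
By Steps 2--4 and symmetry, $d\ob$ maps the tangent spaces of both $P$ and $P'$ isomorphically onto $\ker\theta$. By Step 2 and Nakayama's lemma, $I$ is generated by the components of a projection of $\ob$ to $\ker\theta$. So $N$ is the graph of an isomorphism.

For $z\in N$, the form $\tr(R^{2n})\in F_z^{2n}$ represents a nonzero multiple of the rational class $\gamma$, which is therefore a Hodge class. Thus $\gamma_*(\sigma_b^n)$ spans $H^{2n,0}(X'_{b'})$. The map $b'\mapsto H^{2n,0}(X'_{b'})$ is an immersion, so $b'$ depends only on $b$. By symmetry $b$ depends only on $b'$.
\end{proof}

\begin{prop}\label{onlyif}
Up to a shift, $K$ induces a parallel transport Hodge isometry $f$ with $f(\beta)\equiv\beta'$.
\end{prop}

\begin{proof}
For $z\in N$ near $0$, the deformed kernel $K_z$ is pointlike. Indeed, the dimensions of the Ext groups are upper semicontinuous, and the identity stays nonzero because the Laplacian in degree $-1$ stays invertible.

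Take $b$ very general, so that $\NS(X_b)=\NS(X'_{b'})=0$. These orbifolds contain no curves and no divisors. Since $b'$ does not depend on $s$, Lemma \ref{support} applies to $K_z$ for all but countably many $s$. The map $g$ it provides is an isomorphism by (M3). The images of the $W_i$ in $X'_{b'}$ have codimension at least $2$, so the $[W_i]$ act by zero on $H^0$ and $H^2$. After a shift, $K$ thus induces the map $f=g_*$. It is a parallel transport operator, and it is a Hodge isometry because $\gamma$ is a Hodge class.

For each such $z$, Lemma \ref{support} also gives $c\in H^2(X'_{reg},\Z)$ with
\[q\big(s'\bar\sigma'-sf(\bar\sigma)-c,\ \sigma'_{b'}\big)=0.\]
These are countably many analytic conditions on $N$, and together they cover a set of full measure. So one of them holds identically. At $z=0$ it says $f(\beta)\equiv\beta'$.
\end{proof}

\section{Crossing the walls of the K\"ahler cone}\label{walls}

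\subsection{The flop of the Kuranishi family}

Let $\pi\colon X\to Y$ be an \emph{elementary contraction}, that is, a bimeromorphic morphism onto a normal compact K\"ahler space whose contracted curves span a line $\Q\ell\subset\NS(X)_\Q$. We take $\ell$ integral and of positive degree on these curves, and freely replace it by a multiple. We have $q(\ell)<0$. Grauert--Riemenschneider vanishing shows that $Y$ has rational singularities, and so $\pi^*H^2(Y,\R)=\ell^\perp$ \cite[Lemma 3.3]{HP}. Modulo $\ell^\perp$, a K\"ahler class is a positive multiple of $\ell$. Hence the line bundle $L$ of class $\ell$ is $\pi$-ample.

Let $\cX^+\to B$ be the Kuranishi family of $X$; we shrink $B$ when needed. By \cite[Proposition 11.4]{KM}, $\pi$ extends to a morphism $\pi^+\colon\cX^+\to\cY$ onto a flat deformation of $Y$, with $R\pi^+_*\cO=\cO$. Choose a relative symplectic form $\sigma$. By (M1) there are coordinates $(t,w)$ on $B$ with $[\sigma]\in t\ell+\ell^\perp$. Put $B_0=\{t=0\}$.

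The next lemma says that, locally over $\cY$, the slices $w=\text{const}$ are exact twistor deformations in the sense of \cite{Ka2}.

\begin{lemma}\label{eta}
Every $y\in Y$ has a neighborhood $V\subset\cY$ with a relatively ample line bundle $\cL$ of class $\ell$ on the space underlying $\cX^+_V$, unique locally over $V$. After rescaling $\sigma$ by a constant, the $\C^*$-bundle $M=\Spec\bigoplus_{j\in\Z}\cL^j$ carries an invariant $1$-form $\eta$ such that $\eta(z\partial_z)=t$, and $d\eta=\sigma$ on the fibers over $B$. Here $z\partial_z$ is the Euler field. The form $d\eta$ is symplectic on the fibers of $w$.
\end{lemma}

\begin{proof}
The exponential sequence gives $R^1\pi^+_*\cO^\times=R^2\pi^+_*\Z$, and hence $\cL$. Work with germs along $F=\pi^{-1}(y)$. By the relative Poincar\'e lemma, $\mathbb H^2(\Omega^\bullet_{\cX^+/B})=H^2(F,\C)\otimes\cO_{B,0}$. In this group $[\sigma]=t\,c_1(\cL)$, because $\ell^\perp$ restricts to zero on $F$. As $H^1(\cO)=0$, the equality already holds in $\mathbb H^2(\Omega^{\geq1}_{\cX^+/B})$.

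So, up to the rescaling, there are local generators $z_i$ of $\cL$ and relative primitives $\eta_i$ of $\sigma$ such that the forms $\eta_i+t\,dz_i/z_i$ glue. The glued relative form lifts to an absolute one, again since $H^1(\cO)=0$. Finally $\iota_{z\partial_z}d\eta=-dt$ and $\sigma$ is symplectic, which gives the last assertion.
\end{proof}

\begin{prop}\label{flop}
There is a small modification $\pi^-\colon\cX^-\to\cY$ with the following properties.
\begin{itemize}
\item[(i)] Over $t\neq0$, both $\pi^\pm$ are isomorphisms of the underlying spaces. Locally over $\cY$, the diagram $\cX^+\to\cY\leftarrow\cX^-$ is the product of its slice $w=0$ with $B_0$.
\item[(ii)] The bundles $\cL$ extend to relatively anti-ample line bundles on $\cX^-_V$.
\item[(iii)] $\cX^-\to B$ is the Kuranishi family of an irreducible symplectic orbifold $X^-$. Under the resulting parallel transport Hodge isometry $H^2(X)=H^2(X^-)$, the class $-\ell$ is ample over $Y$.
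\end{itemize}
\end{prop}

\begin{proof}
Over $t\neq0$, the form $\eta/t$ is a holomorphic connection on the relatively ample bundle $\cL$. So no curve is contracted there, and $\pi^+$ is an isomorphism. In particular $\pi^+$ is small and $\cY$ has Gorenstein canonical singularities.

Lift $\partial/\partial w_i$ to the vector field on $M$ which is $d\eta$-orthogonal to the fibers of $w$. It is invariant and kills $t$, so it descends to $\cX^+_V$ and to $V$. The flows of these fields give the product structure.

On a klt analytic space, the graded algebra of any Weil divisor is locally finitely generated \cite{Fuj}. So the spaces $\operatorname{Projan}\bigoplus_{m\geq0}\pi^+_*\cL^{-m}$ exist. They glue to a normal small modification $\cX^-$ satisfying (i) and (ii).

Let $z$ generate $\cL$ near a point of $\cX^-$. Outside codimension $2$, the Hamiltonian field of $\log z$ along the fibers of $w$ is defined and invariant, and it lifts $\pm\partial/\partial t$. It descends to $\cX^-$ and extends by normality. Hence $\cX^-\to B$ is locally trivial. Its fibers over $t\neq0$ are those of $\cX^+$. So $X^-$ is an orbifold, singular in codimension at least $4$, with simply connected smooth locus. The form $\sigma$ extends and stays nondegenerate, by Hartogs' theorem.

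The second direct images of $\cO$ on $B$ for $\cX^+$, $\cY$ and $\cX^-$ are the same line bundle. The two sections of it defined by $\ell$ agree for $t\neq0$, hence everywhere. So $\ell$ is the class of a line bundle on $X^-$, which is anti-ample over $Y$ by (ii). Therefore $X^-$ is K\"ahler, and is an irreducible symplectic orbifold. The two families have the same period map, and (iii) follows from (M1).
\end{proof}

Let $\cU\subset\cY$ be the locus where $\cY\to B$ is smooth. Both $\pi^\pm$ are isomorphisms over $\cU$. Its complement has codimension at least $3$ in $\cY$, and at least $2$ in $\cX^\pm$.

\subsection{Tilting systems}

\begin{defi}
A \emph{tilting system} along $Y$ consists of open sets $V_i\subset\cY$ covering $Y$, and of tilting bundles $E_i^\pm$ on $\cX^\pm_{V_i}$ which agree over $\cU$, such that $E_i^+$ and $E_j^+$ are isomorphic locally over $V_i\cap V_j$.
\end{defi}

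No cocycle condition is imposed. As $Y$ is compact, it is enough to check the conditions at the points of $Y$. The following result is proved in Section \ref{tilting}.

\begin{thm}\label{system}
Every elementary contraction admits a tilting system.
\end{thm}

\begin{prop}\label{kernel}
For every $\beta\in H^2(\cY,\cO)$, there is an invertible kernel on $\cX^+\times_B\cX^-$ between the $\beta$-twisted categories, which is the structure sheaf of the diagonal over $t\neq0$.
\end{prop}

\begin{proof}
We may assume that finitely many $V_i$ cover $\cY$, and that the twist is trivial on each. Fix $V=V_i$ and put $A=\pi^+_*\cEnd E^+=\pi^-_*\cEnd E^-$. This algebra is flat over $B$. For signs $\epsilon,\delta$, the bundle $E^{\epsilon\vee}\boxtimes E^\delta$ is tilting over $V\times_BV$, with algebra $A^{op}\boxtimes A$; this follows from the K\"unneth formula and the proof of Lemma \ref{gen}. For $\epsilon=\delta$, the sheaf $\cO_\Delta$ corresponds to the diagonal bimodule $A$, which is therefore perfect. Let $K^{\epsilon\delta}$ be the perfect complex corresponding to this bimodule in general. It is supported on the fiber product over $V$, and it equals $\cO_\Delta$ over $t\neq0$.

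The transform with kernel $K^{\epsilon\delta}$ sends $E^\epsilon$ to $E^\delta$, compatibly with the action of $A$. So both convolutions of $K^{+-}$ and $K^{-+}$ correspond to the diagonal bimodule, and are isomorphic to $\cO_\Delta$.

Over any open subset of $V$, the complex $K^{\epsilon\delta}$ has no negative self-extensions. Its endomorphisms form the center of $A$, so they are determined by their restriction to $t\neq0$. A local isomorphism $E_i^+\cong E_j^+$ extends to the bundles $E^-$ and gives an isomorphism $K_i^{\epsilon\delta}\cong K_j^{\epsilon\delta}$ which is the identity over $t\neq0$. These isomorphisms are thus independent of choices and satisfy the cocycle condition. A function on $\cY$ acts on $K_i^{\epsilon\delta}$ in the same way through the two factors, so the twisted cocycle condition holds too. By the gluing lemma for complexes without negative self-extensions \cite[3.2.4]{BBD}, we obtain global twisted kernels. Their convolutions are isomorphic to $\cO_\Delta$ locally over $\cY$. So they are line bundles on the diagonal, and the kernels are invertible.
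\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{twisted}}\label{proof}

Let $f$ be a parallel transport Hodge isometry; it preserves the positive cones. Choose a K\"ahler class $\alpha_0$ on $X$ and a class $\alpha_1$ with $f(\alpha_1)$ K\"ahler, and put $\alpha_s=(1-s)\alpha_0+s\alpha_1$. For a very general choice, $\alpha_1$ is orthogonal to no nonzero class of $\NS(X)$, and no $\alpha_s$ is orthogonal to two independent ones.

Start with $X_0=X$. If $\alpha_1$ is not K\"ahler on $X_i$, let $s_i$ be the parameter at which the segment leaves the K\"ahler cone of $X_i$. By (M5), $\alpha_{s_i}$ defines a contraction $X_i\to Y$. By our choice, it is elementary and $s_i<1$. Let $\ell_i$ be its class, and put $X_{i+1}=X_i^-$. For $s$ slightly larger than $s_i$, the class $\alpha_s$ is the pullback of a K\"ahler class close to $\alpha_{s_i}$, minus a small positive multiple of $\ell_i$. It is therefore K\"ahler on $X_{i+1}$, and we can continue.

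We claim that the process stops. Only finitely many classes of bounded square in $\NS(X)$ are orthogonal to a point of the segment, so (M4) settles the case $b_2\geq5$. If $\NS(X)$ has rank at most $1$, there is at most one step.

There remains the case where $b_2=4$ and $\NS(X)$ has rank $2$, so that $X$ is projective. Suppose that $X_i\to Y$ contracts a divisor. By (M3) and the negativity lemma, this divisor is anti-ample over $Y$ on both $X_i$ and $X_{i+1}$, so they are isomorphic over $Y$. The isomorphism acts on $H^2(X,\Z)$ as the reflection in $\ell_i$. Primitive vectors defining integral reflections have bounded square, so there are finitely many such steps. All later steps are flops, and identify $H^2$ by strict transform. Every rational class in the positive cone is big, by semicontinuity, since by (M1) it is ample on a small deformation of Picard number one. So the segment lies in the big cone, and the finiteness of models \cite[Theorem E]{BCHM} proves the claim.

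Let $X_m$ be the last orbifold. By (M2), $f$ is induced by an isomorphism $X_m\cong X'$. All the Kuranishi families have the same base $B$. Extend $\beta$ over $B$ and convolve the kernels of Proposition \ref{kernel}. We obtain a family of equivalences whose general member is the structure sheaf of the graph of an isomorphism acting as $f$. The Chern character is constant in this family. So the central member is a filtered equivalence $D(X,\beta)\to D(X',f(\beta))$ inducing $f$. By Section \ref{superconn} we may replace $f(\beta)$ by any $\beta'\equiv f(\beta)$.

Together with Proposition \ref{onlyif}, this proves Theorem \ref{main}(ii). Part (i) follows by (M2). In Theorem \ref{twisted}, the first assertion and (a)$\Rightarrow$(c) are Lemma \ref{support}. The implication (c)$\Rightarrow$(b) is (M3), and (b)$\Rightarrow$(a) is Theorem \ref{main}(ii).\qed

\section{Construction of tilting systems}\label{tilting}

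\subsection{Reduction to an algebraic family}

\begin{lemma}\label{transport}
It suffices to construct a tilting system along $Y_b$ for the restriction of the families to one curve germ $S\subset B$, transversal to $B_0$ at a point $b$ sufficiently close to $0$.
\end{lemma}

\begin{proof}
Tilting bundles are rigid: if two bundles in a flat family have isomorphic tilting restrictions to one member, they are isomorphic near each fiber of that member over the base of the contraction. Indeed their $\cHom$ is acyclic by Nakayama's lemma, so the isomorphism lifts.

Choose finitely many product charts $\phi_i\colon V_i\times B_0\to\cY$, with $V_i$ open in the slice $w=0$, and open sets $V'_i\Subset V_i$ covering $Y$. For small $w$ the map $\psi_w=\phi_j(\cdot,w)^{-1}\phi_i(\cdot,w)$ is defined on $V'_i\cap V'_j$, and $\psi_0$ is the identity. Write $S$ as a graph $w=\nu(t)$. Pulling back the given system by $\phi_i(\cdot,\nu(t))$ gives a system $e_i$ along $V_i\cap Y$. By rigidity, the germ of $\psi_{u\nu(t)}^*e_j$ at a point of $V'_i\cap V'_j\cap Y$ is independent of $u\in[0,1]$. So $e_i$ and $e_j$ agree there, and we get a system on the slice. Extend it by pullback in the product charts. The extensions are compatible, again by rigidity.
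\end{proof}

We now choose $S$ algebraic. The $Y_b$ with $b\in B_0$ are small locally trivial deformations of a primitive symplectic variety. As $\ell^\perp$ has three positive directions, they are projective for a dense set of $b$, by the projectivity criterion \cite[Theorem 1.2]{BL}. Fix such a $b$ and a very ample $H$ on $Y_b$ without higher cohomology. It extends over a smooth hypersurface $B_H$ transversal to $B_0$. Let $P\to B_H$ be the bundle of projective frames of its spaces of sections.

The map $\Def(X_b)\to\Def(Y_b)$ is finite and surjective \cite[Theorem 1]{Nam}. So the germ of $P$ maps finitely onto the germ of the Hilbert scheme, and hence onto its normalization. At a general point of the divisor $t=0$, the latter map has the form $(t,x)\mapsto(t^e,x)$ in suitable coordinates. Take the preimage of an algebraic curve transversal to the image of this divisor. It is the germ of an algebraic curve $S$, transversal to $B_0$, over which $\cY_S$ is a projective algebraic family.

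The modifications $\cX^\pm_S\to\cY_S$ are trivial away from one fiber. They therefore extend to a compactification, and are algebraic spaces by Artin's theorem on Moishezon spaces \cite{Art}. We give them their smooth stack structures. \emph{From now on we drop the subscript $S$}, write $Y$ for the central fiber, and take for $t$ an algebraic coordinate. We shrink $S$ around $t=0$ when needed.

A \emph{chart} is a triple $(V,\cL,\eta)$ of algebraic data. Here $V$ is affine and \'etale over $\cY$, with central fiber $V_0$. The line bundle $\cL$ extends $L$, and is ample on the coarse space of $\cX^+_V$ and anti-ample on that of $\cX^-_V$. The form $\eta$ is an invariant $1$-form on $M$ with $\eta(z\partial_z)=t$ and $d\eta$ symplectic. By Hartogs' theorem it has the same properties over $\cX^-_V$.

Charts cover $Y$. Indeed, $L$ extends \'etale locally, and locally uniquely, by $R^{>0}\pi^+_*\cO=0$ and Artin approximation. The form of Lemma \ref{eta}, multiplied by a unit to account for the change of coordinate, can be approximated modulo $\mathfrak m_y^2$ by algebraic solutions of the linear equation $\eta(z\partial_z)=t$.

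Fix finitely many charts covering $Y$. Cover their overlaps, along $Y$, by affine \'etale $V$ over which the two line bundles are identified. Over such a $V$ the two forms are joined by the family
\begin{equation}\label{pencil}
\eta_s=(1-s)\eta_0+s\eta_1 .
\end{equation}
Its differential is symplectic over a principal open set $V'\subset V\times\mathbb A^1$ containing $V\times\{0,1\}$.

We spread out all these data, and the finitely many further ones chosen in Proposition \ref{count}, over a smooth $\Z$-algebra $\mathfrak o\subset\C$. We localize $\mathfrak o$ so that smoothness, tameness, the codimension bounds and the finitely many vanishing statements we use hold in all reductions. Let $p$ be large, and reduce along a homomorphism $\mathfrak o\to k=\overline{\mathbb F}_p$. The Frobenius twist $\cY^{(1)}$ is another reduction. Lift the corresponding homomorphism to an embedding of $\mathfrak o$ in the Witt ring $\mathbb W=W(k)$, and extend $\mathfrak o\subset\C$ to an embedding $\mathbb W\subset\C$.

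The varieties $V$ and $V_0$ have rational Gorenstein singularities, so their reductions are locally Frobenius split \cite{Har,MS}. Consequently
\begin{equation}\label{mcm}
F_*\cO_V/\cO\ \text{ and }\ F_*\cO_{V_0}/\cO\ \text{ are maximal Cohen--Macaulay.}
\end{equation}

\subsection{Rigid Azumaya algebras}

Let $T$ be a Noetherian scheme with a regular morphism to $\cY^{(1)}$, $\cY_{\mathbb W}$ or $\cY_\C$. An Azumaya algebra of degree $p^n$ on $\cU_T$ is \emph{admissible} if it extends to acyclic Azumaya algebras $\cA^\pm$ on $\cX^\pm_T$, and if $\pi^\pm_*\cA^\pm/\cO_T$ is maximal Cohen--Macaulay. The extensions are unique by Hartogs' theorem. Let $\cT_T$ be the \'etale sheaf on $T$ of local isomorphism classes of admissible algebras, and put $\cT=\cT_{\cY^{(1)}}$.

\begin{lemma}\label{rigid}
For $T\to\cY^{(1)}$ regular, $\cT_T$ is the inverse image of $\cT$. Moreover, $\cT$ is the restriction of $\cT_{\cY_{\mathbb W}}$ to the special fiber.
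\end{lemma}

\begin{proof}
Let $O$ be the henselization, at a closed point, of a scheme smooth over $\cY^{(1)}$, and let $a$ be a relative coordinate. Alternatively, let $O$ be the henselization of $\cY_{\mathbb W}$ at a closed point of the special fiber, and let $a=p$. We show that restriction from $O$ to $O/a$ is bijective on isomorphism classes.

The deformations of $\cA^\pm$ are governed by $H^1$ and $H^2$ of $\cA^\pm/\cO$, which vanish. So these algebras, and isomorphisms between them, lift to all orders in $a$. Their identification over $\cU$ lifts as well, since $H^1(\cU,\cA/\cO)=0$ by the Cohen--Macaulay condition and the codimension bound. It amounts to an isomorphism of the finite algebras $\pi^\pm_*\cA^\pm$. Grothendieck's existence theorem \cite{Ols} and approximation for the henselian pair $(O,a)$ \cite{Pop} give lifts over $O$. Admissibility passes between $O$ and $O/a$ by Nakayama's lemma.

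This proves the second assertion, and the first for smooth $T$. In general $T$ is locally a limit of smooth schemes $T_i$ \cite{Pop}, and an admissible algebra descends to some $T_i$. It is admissible near the image of $T$, because $T\to T\times_{\cY^{(1)}}T_i\to T_i$ is a section of a smooth morphism followed by a regular morphism. So we may pass to the limit.
\end{proof}

\subsection{Quantization}

We recall three results of Bezrukavnikov and Kaledin \cite{BK}, as presented in \cite[Sections 1 and 2]{BV}. Let $\mathsf A_h$ be the Weyl algebra over $k[[h]]$ on $n+1$ pairs of generators with $[y_i,x_j]=\delta_{ij}h$, modulo the relations $x_i^p=y_i^p=0$. Put $\mathsf A_0=\mathsf A_h/h$.
\begin{itemize}
\item[(Q1)] On a smooth scheme $M$ of relative dimension $2n+2$, a $1$-form $\eta$ with $d\eta$ symplectic defines a restricted Poisson structure $a^{[p]}=H_a^{p-1}(\eta(H_a))-\eta(H_a^p)$. With this structure, $F_*\cO_M$ is flat locally on $M^{(1)}$ isomorphic to $\mathsf A_0$. It thus defines a torsor under the group scheme $G_0$ of restricted Poisson automorphisms of $\mathsf A_0$.
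\item[(Q2)] The map $G=\operatorname{Aut}(\mathsf A_h)\to G_0$ is surjective. Its kernel is the group $\mathsf A_h^\times/k[[h]]^\times$ of inner automorphisms.
\item[(Q3)] A lift of the torsor to $G$ gives a quantization with center $\cO_{M^{(1)}}[[h]]$, which is Azumaya after inverting $h$. Any lift $\tilde a$ of a function $a$ satisfies $\tilde a^p=a^{(1)}+h^{p-1}a^{[p]}$ modulo $h^p$.
\end{itemize}
We do not use the formula of \cite{BK} for the Brauer class, which was corrected in \cite{BV}.

\begin{prop}\label{quant}
A chart determines graded sheaves of $\cO[[h]]$-algebras $\cR=\bigoplus_{j\in\Z}\cR_j$ on both $\cX_V^{\pm(1)}$, which agree over $\cU$ and quantize $M$. Each $\cR_j$ is $h$-flat and complete, with $\cR_j/h=F_*\cL^j$ and $\cR_{j+p}=\cR_j\otimes\cL^{(1)}$. There is a lift $\tau\in\Gamma(\cR_0)$ of $t$ such that
\[[\tau,a]=jha\quad(a\in\cR_j),\qquad\tau^p-h^{p-1}\tau=t^{(1)}.\]
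Up to isomorphism, the construction commutes with \'etale base change. It also applies to the family \eqref{pencil}, relative to $\mathbb A^1$, and commutes with restriction to $s=0,1$.
\end{prop}

\begin{proof}
Let $\iota$ be the anti-involution of $\mathsf A_h$ fixing the generators and sending $h$ to $-h$. The truncations of the kernel in (Q2) have $p$-power exponent, so square roots in this kernel exist and are unique. For $g\in G$, the element $g\,(g^{-1}\iota g\iota)^{1/2}$ commutes with $\iota$. Hence the centralizer $G^\iota$ surjects onto $G_0$. The graded pieces of the kernel in (Q2) are $\mathsf A_0^\times/\mathbb G_m$, on which $\iota$ acts by inversion, and copies of $\mathsf A_0/k$, on which it acts by signs. So the kernel of $G^\iota\to G_0$ is an iterated extension of copies of $\mathsf A_0/k$.

As $\eta$ is invariant, (Q1) gives a $G_0$-torsor on $[M^{(1)}/\mathbb G_m]$, where $\mathbb G_m$ acts through Frobenius. The obstructions to lifting it to $G^\iota$, and to identifying two lifts, lie in $H^2$ and $H^1$ of $F_*\cO_{\cX}/\cO$. These groups vanish on $\cX^\pm_V$. The first cohomology also vanishes on $\cU_V$, by \eqref{mcm}. So lifts exist on both sides, are unique, and agree over $\cU$. Taking weight spaces gives $\cR$, with an anti-involution $\iota$.

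We construct $\tau$ locally. After inverting $h$, the degree derivation is linear over the center, hence inner by (Q3). If an element representing it has a pole of order at least $2$, its leading coefficient is Poisson central, and can be removed by subtracting a central element. So the derivation is $h^{-1}[\tau,\cdot\,]$ with $\tau$ regular. We choose the sign of $h$ so that $t$ generates the Euler field. Then $\tau$ and $t$ have the same Hamiltonian field modulo $h$, and we may take $\tau$ to lift $t$, to have degree $0$, and to be $\iota$-invariant.

The element $c=\tau^p-h^{p-1}\tau-t^{(1)}$ is central and even in $h$. By (Q1), $t^{[p]}=t$. So by (Q3) $c$ is divisible by $h^p$, and hence by $h^{p+1}$. The remaining freedom is to add $ha$ to $\tau$, with $a$ central of degree $0$ and odd in $h$. This adds $h^p(a^p-a)$ to $c$. Exactly one choice of $a$ gives $c=0$, so the local solutions glue. The argument is the same relative to $\mathbb A^1$, and the compatibilities follow from uniqueness.
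\end{proof}

Put
\[C=\cO(V^{(1)})[[h]][\tau]/(\tau^p-h^{p-1}\tau-t^{(1)}),\qquad T=\Spec C[h^{-1}].\]
The morphism $T\to\cY^{(1)}$ is regular. Its fiber $T_0$ over $t^{(1)}=0$ is a disjoint union of copies of $\Spec\cO(V_0^{(1)})((h))$, given by $\tau=\lambda h$ for $\lambda\in\mathbb F_p$. By Grothendieck's existence theorem we regard the $\cR_j$ as coherent sheaves on $\cX^{\pm(1)}_C$, with $\tau$ acting on the right. Let $\cA=\cR_0[h^{-1}]$.

\begin{lemma}\label{sections}
The algebra $\cA$ is admissible near $T_0$. Its germs along $\tau=\lambda h$ come from a section $a_\lambda\in\Gamma(Y^{(1)},\cT)$ which is independent of the chart.
\end{lemma}

\begin{proof}
Modulo $h$, the sheaf $\cR_0$ is the direct image of $\cO$ under Frobenius relative to $t$. So $\cR_0$ is acyclic and locally free of rank $p^{2n}$. Its geometric fibers over $h=0$ are truncated polynomial algebras with a symplectic bracket, and have no nontrivial Poisson ideals. Every geometric point with $h\neq0$ specializes to $h=0$ along a valuation ring. A nontrivial two-sided ideal in its fiber would have a saturation stable under $h^{-1}[\cdot,\cdot]$, and would reduce to a nontrivial Poisson ideal. So these fibers are simple, and $\cA$ is Azumaya. The sequence $(h,\tau)$ is regular on $\Gamma(\cR_0)/C$, with quotient $F_*\cO_{V_0}/\cO$. By \eqref{mcm}, $\cA$ is admissible near $T_0$.

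For a $k$-algebra $O$ of finite type, $O\to O((h))$ is faithfully flat. Its fibers are geometrically connected, because $O'\otimes_OO((h))=O'((h))$ is a domain for every domain $O'$ finite over $O$. So sections of the inverse image of an \'etale sheaf descend. With Lemma \ref{rigid}, this gives $a_\lambda$ over $V_0^{(1)}$.

The same construction for the family \eqref{pencil} gives a section of the inverse image of $\cT$ on $V_0'^{(1)}$. The fibers of $V'_0\to V_0$ are connected, so this section has the same restrictions to $s=0$ and $s=1$. Hence the sections given by different charts agree.
\end{proof}

\subsection{Generation}

\begin{prop}\label{count}
There is a constant $c$, independent of $p$, such that at each closed point $y\in Y^{(1)}$, all but at most $c$ of the germs $a_\lambda$ generate on both $\cX^+$ and $\cX^-$.
\end{prop}

\begin{proof}
We work in one chart and on $\cX^+$. The other side is treated by replacing $\cL$ with $\cL^{-1}$.

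\smallskip\noindent\textbf{Step 1: A bound for Poisson traces.}
Let $\mathfrak m\subset\cO(V^{(1)})$ be the ideal of $y$, and put
\[H=\cO(V_0)/\big(\mathfrak m\cO(V_0)+\{\cO(V_0),\cO(V_0)\}\big).\]
We bound $\dim H$ using the $D$-module of \cite{ES}. In characteristic zero, embed $V_0$ in $\mathbb A^e$ with equations $f_i$, and lift the derivations $\{x_j,\cdot\}$ to vector fields $\xi_j$. Let $\Xi\subset T^*\mathbb A^e$ be defined by the $f_i$ and the symbols of the $\xi_j$. The symplectic variety $V_0$ has finitely many symplectic leaves \cite{Ka1}, and $\Xi$ is the union of their conormal bundles. So $\dim\Xi=e$. The polynomials of degree at most $m$ thus span a subspace of $\cO(\Xi)$ of dimension at most $c_1m^e$ for $m\geq1$, and this stays true modulo large $p$.

Let $N=k[x]/((x_i-y_i)^p)$, and let $\mathcal D=\End_k(N)$. This is the Weyl algebra modulo the $(x_i-y_i)^p$ and the $\partial_i^p$. Let $\mathcal I$ be the right ideal generated by the $f_i$ and the $\xi_j$. Then $H$ is a quotient of $N/\mathcal IN$, which has dimension $p^{-e}\dim\mathcal D/\mathcal I$. For the order filtration, the graded space of $\mathcal D/\mathcal I$ is a quotient of $\cO(\Xi)$ spanned by monomials of degree less than $2ep$. Hence $\dim H\leq c_1(2e)^e$.

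\smallskip\noindent\textbf{Step 2: Few parameters are bad.}
The modules $R_j=\Gamma(\cR_j)$ are the same on both sides. By Kawamata--Viehweg vanishing, $H^1(\cX^+_V,\cL)=H^1(\cX^-_V,\cL^{-1})=0$. Therefore $R_{\pm1}/h=\Gamma(\cL^{\pm1})$. Since $\cL$ is a line bundle on the affine variety $V\smallsetminus V_0$, we have $t^{c_2}\in\Gamma(\cL)\Gamma(\cL^{-1})$ for some $c_2$ independent of $p$. So the two-sided ideal $I=R_1R_{-1}\subset R_0$ contains a lift of $t^{c_2}$.

Decompose the finite-dimensional $k((h))$-algebra
\[\big(R_0/(I+\mathfrak mR_0)\big)[h^{-1}]=\prod_{\lambda\in\mathbb F_p}Q_\lambda\]
according to the value $\tau=\lambda h$. Call $\lambda$ \emph{bad} if $Q_\lambda\neq0$. In that case $Q_\lambda/[Q_\lambda,Q_\lambda]\neq0$, because $Q_\lambda$ surjects onto a matrix algebra after extending scalars. So the number of bad values is at most the rank of the finite $k[[h]]$-module
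\[R_0/\big(I+\mathfrak mR_0+h^{-1}[R_0,R_0]\big).\]
Modulo $h$, this module is filtered by the powers of $t$, with at most $c_2$ graded pieces, each a quotient of $H$. Hence there are at most $c_1c_2(2e)^e$ bad values.

\smallskip\noindent\textbf{Step 3: Twists of $\cA$.}
In characteristic zero, on the coarse space, put $Z_0=\cO$ and choose exact sequences
\[0\to Z_{i+1}\to(\cL^{-m_i})^{\oplus r_i}\to Z_i\to0\qquad(0\leq i\leq2n+1)\]
with $m_i\geq1$ and $H^1(Z_i\otimes\cL^{m_i})=0$. Put $d=\max m_i$. Each $\cR_j$ is locally free of rank one over $\cR_0$. By the vanishing, the twists of these sequences by $\cL^j$ lift successively to exact sequences of $h$-flat right $\cR_0$-modules, starting from $\cR_j$, with middle terms $\cR_{j-m_i}^{\oplus r_i}$. As $H^{2n+2}$ of every coherent sheaf vanishes, $\cR_j$ is a summand of the resulting partial resolution. Thus
\begin{equation}\label{recursion}
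\cR_j\in\langle\cR_{j-d},\dots,\cR_{j-1}\rangle\quad\text{for all }j.
\end{equation}

Suppose that none of $\lambda+1,\dots,\lambda+d$ is bad; by Step 2 this excludes a bounded number of $\lambda$. Let $v_\lambda\in T$ be the point $(y,\tau=\lambda h)$. For $1\leq j\leq d$, Nakayama's lemma gives an element of $C\cap I$ not vanishing at $v_{\lambda+j}$. Left multiplication by this element on $\cR_j$ factors through a sum of copies of $\cR_{j-1}$. It is invertible near $v_\lambda$, because $\tau a=a(\tau+jh)$ on $\cR_j$. So, over the local ring of $v_\lambda$, the modules $\cR_0,\dots,\cR_d$ lie in $\langle\cA\rangle$. By \eqref{recursion} so do all $\cR_j$ with $j\geq0$, and in particular all $\cA\otimes(\cL^{(1)})^j$ with $j\geq0$.

Now let $N\in D^-_{coh}(\cA)$ over this local ring satisfy $R\Gamma(N)=0$. Then $R\Gamma(N\otimes(\cL^{(1)})^{-j})=0$ for all $j\geq0$, so the direct image of $N$ on the coarse space is zero. By Lemma \ref{gen}(ii), it remains to deduce that $N=0$.

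\smallskip\noindent\textbf{Step 4: Stabilizers.}
If $N\neq0$, its top cohomology sheaf has a nonzero geometric fiber $N_x$. This fiber has no invariants under the stabilizer $\Gamma_x$. Let $c_3$ bound the orders of the stabilizers, and write $\cA_x=\End(E_x)$. For $1\neq g\in\Gamma_x$, choose a lift of $g$ to $\mathrm{GL}(E_x)$ of order prime to $p$, and let $\chi$ denote Brauer characters. Specializing to $h=0$, we get
\[|\chi_{E_x}(g)|^2=\chi_{\cA_x}(g)=\prod_{i=1}^{2n}(1+\zeta_i+\dots+\zeta_i^{p-1})\leq c_3\,p^{2n-1}.\]
Here the $\zeta_i$ are the eigenvalues of $g$ on the relative cotangent space, and they are not all $1$. Since $N_x$ is the tensor product of $E_x^\vee$ with a multiplicity space, $|\chi_{N_x}(g)|\leq\sqrt{c_3/p}\,\dim N_x$. For $p>c_3^3$ the average of $\chi_{N_x}$ over $\Gamma_x$ is therefore positive, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{system}}

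The scheme $Y_{\mathbb W}$ is proper. By Lemma \ref{rigid} and proper base change for sheaves of sets \cite[XII, 5.1]{SGA}, each $a_\lambda$ lifts to a section of $\cT_{\cY_{\mathbb W}}$ over $Y_{\mathbb W}$. It thus gives a section over the complex variety $Y$. Let $Y_\lambda\subset Y$ be the closed set where this section fails to generate on one of the two sides.

The set $Y_\lambda$ is a union of symplectic leaves. To see this, represent $a_\lambda$ by $\cA^\pm$ over an affine \'etale $V$. By Lemma \ref{gen}, generation can be tested on the central fibers over $V_0$. A Hamiltonian field $\xi$ on $V_0$ lifts to these central fibers, and $\exp(u\xi)$ is an automorphism of their base change to $\cO(V_0)[[u]]$. It preserves the isomorphism classes of $\cA^\pm$, because $H^1(\cA^\pm/\cO)=0$. So it preserves the locus of non-generation, which is the preimage of $Y_\lambda$. Hence $\xi$ is tangent to $Y_\lambda$.

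Let $Y$ have $m$ leaves, and choose a point on each. These points specialize to closed points of $Y^{(1)}$. For $p>mc$, Proposition \ref{count} gives a $\lambda$ for which $a_\lambda$ generates at all the specializations. By Lemma \ref{gen} it generates at the chosen points. Therefore $Y_\lambda$ is empty.

It remains to split the algebras, which we do analytically. Let $\mathcal N^i$ be the restriction to $Y$ of $R^i\pi^+_*\Z$, computed on the stack. These sheaves are constructible and independent of $p$. So we may assume that the stalks of $\mathcal N^2$ and $\mathcal N^3$, and the group $H^1(Y,\mathcal N^2)$, have no $p$-torsion. The exponential sequence identifies $\mathcal N^2$ and $\mathcal N^3$ with $R^1\pi^+_*\cO^\times$ and $R^2\pi^+_*\cO^\times$.

The local Brauer classes of $\cA^+$ are killed by $p^n$, so they vanish. Thus, locally over $\cY$, we have $\cA^+=\cEnd(E^+)$, with $E^+$ unique up to a line bundle. The classes $c_1(E^+)$ define a section of $\mathcal N^2/p^n$ over $Y$, and this lifts to a section of $\mathcal N^2$. Requiring $c_1(E^+)$ to equal a fixed lift determines the germs of $E^+$ up to isomorphism.

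Finally, let $E^-$ be the reflexive extension of $E^+|_{\cU}$ to $\cX^-$. It is a reflexive module of rank $p^n$ over the Azumaya algebra $\cA^-$ of degree $p^n$, on a smooth stack. So it is locally free, and $\cA^-=\cEnd(E^-)$. The bundles $E^\pm$ form a tilting system, and Lemma \ref{transport} completes the proof.\qed

\begin{thebibliography}{MTTW}\small
\bibitem[Art]{Art} M. Artin, Algebraization of formal moduli II, Ann. of Math. 91 (1970).
\bibitem[BL]{BL} B. Bakker, C. Lehn, The global moduli theory of symplectic varieties, J. Reine Angew. Math. 790 (2022).
\bibitem[Bec]{Bec} T. Beckmann, Derived categories of hyper-K\"ahler manifolds: extended Mukai vector and integral structure, Compos. Math. 159 (2023).
\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, Faisceaux pervers, Ast\'erisque 100 (1982).
\bibitem[BK]{BK} R. Bezrukavnikov, D. Kaledin, Fedosov quantization in positive characteristic, J. Amer. Math. Soc. 21 (2008).
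\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, Existence of minimal models for varieties of log general type, J. Amer. Math. Soc. 23 (2010).
\bibitem[Blo]{Blo} J. Block, Duality and equivalence of module categories in noncommutative geometry, CRM Proc. Lecture Notes 50 (2010).
\bibitem[BV]{BV} E. Bogdanova, V. Vologodsky, On the Bezrukavnikov--Kaledin quantization of symplectic varieties in characteristic $p$, arXiv:2011.08259.
\bibitem[BF]{BF} R.-O. Buchweitz, H. Flenner, A semiregularity map for modules and applications to deformations, Compos. Math. 137 (2003).
\bibitem[DWZ]{DWZ} W. Donovan, C. Wang, N. Zhang, The D-equivalence conjecture for hyperk\"ahler varieties of generalized Kummer type, arXiv:2611.04118.
\bibitem[ES]{ES} P. Etingof, T. Schedler, Poisson traces and D-modules on Poisson varieties, Geom. Funct. Anal. 20 (2010).
\bibitem[Fuj]{Fuj} O. Fujino, Minimal model program for projective morphisms between complex analytic spaces, arXiv:2201.11315.
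\bibitem[HX]{HX} C. Hacon, L. Xie, On the K\"ahler MMP and the transcendental base-point-free theorem, arXiv:2607.24986.
\bibitem[Har]{Har} N. Hara, A characterization of rational singularities in terms of injectivity of Frobenius maps, Amer. J. Math. 120 (1998).
\bibitem[HS]{HS} M. Hartlieb, S. Shah, Equivalences via twisted hyperholomorphic sheaves from transverse Lagrangian fibrations, arXiv:2608.13403.
\bibitem[HP]{HP} A. H\"oring, T. Peternell, Minimal models for K\"ahler threefolds, Invent. Math. 203 (2016).
\bibitem[Huy]{Huy} D. Huybrechts, Fourier--Mukai transforms in algebraic geometry, Oxford Univ. Press, 2006.
\bibitem[HMS]{HMS} D. Huybrechts, E. Macr\`i, P. Stellari, Derived equivalences of K3 surfaces and orientation, Duke Math. J. 149 (2009).
\bibitem[Ka1]{Ka1} D. Kaledin, Symplectic singularities from the Poisson point of view, J. Reine Angew. Math. 600 (2006).
\bibitem[Ka2]{Ka2} D. Kaledin, Derived equivalences by quantization, Geom. Funct. Anal. 17 (2008).
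\bibitem[KM]{KM} J. Koll\'ar, S. Mori, Classification of three-dimensional flips, J. Amer. Math. Soc. 5 (1992).
\bibitem[LMP]{LMP} C. Lehn, G. Mongardi, G. Pacienza, The Morrison--Kawamata cone conjecture for singular symplectic varieties, arXiv:2207.14754.
\bibitem[LO]{LO} M. Lieblich, M. Olsson, Derived categories and birationality, arXiv:2001.05995.
\bibitem[MTTW]{MTTW} Q. Ma, X. Tang, H.-H. Tseng, Z. Wei, Superconnections and Bott--Chern valued Riemann--Roch--Grothendieck for complex orbifolds, I, arXiv:2505.13912.
\bibitem[Mar]{Mar} E. Markman, A survey of Torelli and monodromy results for holomorphic-symplectic varieties, arXiv:1101.4606.
\bibitem[MSYZ]{MSYZ} D. Maulik, J. Shen, Q. Yin, R. Zhang, The D-equivalence conjecture for hyper-K\"ahler varieties via hyperholomorphic bundles, arXiv:2408.14775.
\bibitem[MS]{MS} V. Mehta, V. Srinivas, A characterization of rational singularities, Asian J. Math. 1 (1997).
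\bibitem[Men]{Men} G. Menet, Global Torelli theorem for irreducible symplectic orbifolds, J. Math. Pures Appl. 137 (2020).
\bibitem[MR]{MR} G. Menet, U. Riess, On the K\"ahler cone of irreducible symplectic orbifolds, arXiv:2009.04873.
\bibitem[Nam]{Nam} Y. Namikawa, On deformations of $\Q$-factorial symplectic varieties, J. Reine Angew. Math. 599 (2006).
\bibitem[Ols]{Ols} M. Olsson, On proper coverings of Artin stacks, Adv. Math. 198 (2005).
\bibitem[Pop]{Pop} D. Popescu, General N\'eron desingularization and approximation, Nagoya Math. J. 104 (1986).
\bibitem[SGA4]{SGA} M. Artin, A. Grothendieck, J.-L. Verdier, Th\'eorie des topos et cohomologie \'etale des sch\'emas, Tome 3, Lecture Notes in Math. 305 (1973).
\bibitem[Tae]{Tae} L. Taelman, Derived equivalences of hyperk\"ahler varieties, arXiv:1906.08081.
\end{thebibliography}
\end{document}
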